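\documentclass[leqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,indentfirst}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gp}{\mathbf{G}_p}
\newcommand{\Nil}{\mathbf{Nil}}
\newcommand{\Sol}{\mathbf{Sol}}
\newcommand{\Fin}{\mathbf{Fin}}
\newcommand{\ps}[1]{k\langle\langle #1\rangle\rangle}

\begin{document}

\title[What embeds in images of pro-nilpotent algebras and groups]
{What embeds in homomorphic images of pro-nilpotent algebras and groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An associative algebra over a field is shown to embed in a homomorphic
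image of an inverse limit of nilpotent associative algebras if and only
if it embeds in a Jacobson radical algebra.
A direct product of finite-dimensional nilpotent algebras always suffices.

The corresponding problem is solved for inverse limits of finite
$p$-groups, of finite nilpotent groups, and of finite solvable groups.
A group embeds in an image of a pro-$p$ group if and only if each of its
nonabelian finitely generated subgroups maps onto $\Z/p.$
It embeds in an image of a prosolvable group if and only if it has no
nontrivial finitely generated perfect subgroup.
These conditions therefore describe the groups that can be approximated
by finite $p$-groups, respectively finite solvable groups, with
bi-invariant metrics.
The same method characterizes the weakly sofic groups, and shows that
they include all locally graded groups.

For Lie algebras the problem is solved when the enveloping algebra is an
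Ore domain. The general Lie case is left open.
\end{abstract}
\maketitle

\section{General definitions.}\label{S.defs}

We fix a field $k.$
Algebras are over $k,$ need not have a unit, and are associative unless
they are called Lie algebras.
We write $k+A$ for the result of adjoining a unit to $A,$ and call $A$
(Jacobson) {\em radical} if $1-a$ is invertible in $k+A$ for all $a\in A.$
Nilpotent algebras are radical, and the class of radical algebras is
closed under inverse limits, homomorphic images, and the formation of
matrix algebras.
An inverse limit of nilpotent algebras, or of nilpotent Lie algebras, is
called {\em pro-nilpotent}.

Inverse limits carry a topology, but {\em homomorphisms are not assumed
continuous, and ideals and normal subgroups are not assumed closed}.
In particular, the ideal generated by a set consists of finite sums.

The letter $\cC$ will stand for one of four classes of finite groups:
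the class $\Gp$ of $p$-groups for a prime $p,$ the class $\Nil$ of
nilpotent groups, the class $\Sol$ of solvable groups, or the class $\Fin$
of all finite groups.
A {\em pro-$\cC$ group} is an inverse limit of members of $\cC,$ and
$\hat F$ denotes the pro-$\cC$ completion of a group $F.$
When $F$ is free we regard it as a subgroup of $\hat F.$

A group is {\em approximable} by a class of finite groups if it embeds in
a metric ultraproduct of members of the class, given arbitrary
bi-invariant metrics \cite[\S2]{NST}.
The $\Fin$-approximable groups are called {\em weakly sofic}.
We shall not have to handle metrics: for our four classes, the
$\cC$-approximable groups are known to be the subgroups of homomorphic
images of pro-$\cC$ groups (Lemma~\ref{L.crit}).

A group or Lie algebra $H$ is {\em perfect} if $H=[H,H].$
A group is {\em locally indicable} if each of its nontrivial finitely
generated subgroups maps onto $\Z,$ and {\em locally graded} if each maps
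onto a nontrivial finite group.

\section{Preview of the results, and of their proofs.}\label{S.preview}

Bergman \cite{B} proved that finite-dimensional homomorphic images of
pro-nilpotent algebras are nilpotent.
He also showed that infinite-dimensional images can be very unlike
nilpotent algebras.
They can contain elements with $0\neq y=xyz,$ and, by a theorem of
S\c{a}siada and Cohn \cite{SC}, elements with $0\neq y=xy^2x,$ and simple
subalgebras.
Each of these examples rests on a calculation of its own, and they leave
one wondering how far the phenomenon goes.

Our answer for algebras (Theorem~\ref{T.alg}) is that it goes as far as it
could.
Every such image is radical, and every radical algebra is contained in
such an image.
For groups, whose study is proposed in \cite[\S12.4]{B}, we find that
embeddability in an image of a pro-$p$ or prosolvable group can be read
off from the abelianizations of the finitely generated subgroups
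(Theorem~\ref{T.gp}).

Both problems come down to a question about a free object and its
completion.
If some relators generate an ideal or normal subgroup of the completion,
which elements of the free object does it contain?
Passing to the closure destroys the information we want.
For example, $y$ lies in the closure of the ideal generated by $y-xyz.$
So the proofs have to use the fact that a consequence of the relators is a
{\em finite} sum or product, although its coefficients are infinite
objects.

For algebras, the free object is the algebra $R$ of rational
noncommutative power series.
A finite sum $f=\sum a_i\,r_i\,b_i$ can be written as a matrix product
\begin{equation}\label{d.arb}
f\ =\ a\,r\,b.
\end{equation}
We shall show that if $f$ and $r$ are rational, and~(\ref{d.arb}) has a
solution $a,\,b$ in power series, then it has a rational solution.
To do this we remove letters from the right-hand ends of the terms of
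$rb,$ and work modulo the columns of $r.$
This confines everything to finite-dimensional spaces, and
replaces~(\ref{d.arb}) by a {\em linear} system with rational
coefficients.

For groups, the equation says that an element $f$ of a free group $F$ is a
product of conjugates of relators $r_1,\dots,r_n,$ with conjugating
elements in $\hat F.$
Picture $f$ and the $r_i$ as closed paths in a graph.
If the conjugates lie in a proper open subgroup of $\hat F,$ the paths and
the equation lift to a finite covering graph.
The conjugating elements decide where the lifted paths start, but the
number and the lengths of the paths do not change.
So the paths can be pulled apart in this way only finitely often.
When the process ends we have a finitely generated subgroup $E$ containing
$f,$ such that conjugates of relators generate $\hat E$ topologically.
The image of $E$ in the group being presented then has no nontrivial
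quotient in $\cC,$ and this is where our hypotheses apply.

\section{Some related literature.}\label{S.lit}

The material of \S\ref{S.rat} is known, and is proved there for the
reader's convenience.
The description of rational series by stable subspaces comes from automata
theory \cite{BR}, and their role as free radical algebras is due to Cohn
\cite{C73}.
The argument of \S\ref{S.arb} is related to the proof of the inertia
theorem \cite[Theorem~2.9.15]{C85}, which treats factorizations $f=ab.$
The new point is that a middle factor can be prescribed.
Cohn used ideals of power series algebras in an attempt to extend
\cite{SC} to arbitrary radical algebras, in a note \cite{C71} that was
followed by two corrections.
I have not been able to consult these three items, and I know of no earlier
proof of Corollary~\ref{C.contract}.
The class of rings embeddable in radical rings was studied by Valitskas
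\cite{V}.

Weakly sofic groups were introduced by Glebsky and Rivera \cite{GR}.
Glebsky \cite{G17} related $\cC$-approximability to quotients of pro-$\cC$
groups.
He noted that an argument of Howie \cite{H84} rules out
$\Nil$-approximability for nontrivial finitely generated perfect groups,
and asked whether all groups are $\Sol$-approximable.
Nikolov, Schneider and Thom \cite[\S\S3--4]{NST} then proved the following.
\begin{equation}\label{d.NST1}
\begin{minipage}[c]{.85\textwidth}
A nontrivial finitely generated perfect group is not $\Sol$-approximable.
\end{minipage}
\end{equation}
\begin{equation}\label{d.NST2}
\begin{minipage}[c]{.85\textwidth}
A nontrivial finitely generated weakly sofic group has a nontrivial
quotient approximable by finite simple groups $\mathrm{PSL}_n(q).$
\end{minipage}
\end{equation}
Theorem~\ref{T.gp} contains converses to both: applied to all finitely
generated subgroups, these are the only obstructions.

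Earlier positive results include Glebsky's theorem that a group with a
residually finite normal subgroup and weakly sofic quotient is weakly sofic
\cite{G23}.
Recent preprints prove soficity, and hence weak soficity, of one-relator
groups \cite{Son} and of Thompson's groups \cite{CJM}.
Soficity does not imply approximability by solvable groups, as
(\ref{d.NST1}) shows.

The idea in \S\ref{S.tower} of climbing a tower of coverings is
Papakyriakopoulos's, and was applied to locally indicable groups by Howie
\cite{H81}.
Similar towers are used to compute pro-$p$ closures of subgroups of free
groups \cite{MSW}.
Here the tower is applied to an equation that holds only in the completion,
so that there is no map of a surface to be lifted.

\section{Basic properties of rational series.}\label{S.rat}

In this section and the next, $X$ is a finite set and $\hat R=\ps{X}$ is
the algebra of formal power series in noncommuting indeterminates from $X.$
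We write $\m^j$ for the ideal of series having no terms of degree $<j.$
A matrix $u$ over $\hat R$ has a unique expression
\begin{equation}\label{d.expand}
u\ =\ u(0)+\sum_{x\in X}(\partial_x u)\,x,
\end{equation}
where $u(0)$ is a matrix over $k.$
For matrices that can be multiplied, this gives
\begin{equation}\label{d.prod}
\partial_x(uv)\ =\ u\,(\partial_x v)+(\partial_x u)\,v(0).
\end{equation}

\begin{definition}\label{D.rat}
A $k$-subspace of $\hat R,$ or of the space $\hat R^n$ of columns, is
{\em stable} if every $\partial_x$ carries it into itself.
A series is {\em rational} if it lies in a finite-dimensional stable
subspace.
We write $R$ for the set of rational series, and $R^+$ for $R\cap\m.$
\end{definition}

\begin{lemma}\label{L.rat}
\textup{(i)}~ The rational series are those of the form
$\alpha\,(1-\sum_x C_x\,x)^{-1}\beta,$ where $\alpha$ is a row, $\beta$ a
column, and the $C_x$ square matrices over $k.$

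\textup{(ii)}~ If $u$ and $v$ each lie in a stable subspace of dimension
$\leq d,$ then $u+v$ and $uv$ each lie in one of dimension $\leq d^2+d.$

\textup{(iii)}~ $R$ is a unital subalgebra of $\hat R$ containing $X,$ and
$R^+$ is radical.

\textup{(iv)}~ If $W\subseteq\hat R$ is stable of dimension $\leq d,$ then
$W\cap\m^d=\{0\}.$
\end{lemma}

\begin{proof}
(i): Let the entries of the row $g$ be a basis of a stable subspace, say
$\partial_x g=gC_x,$ and put $C=\sum C_x\,x.$
Then~(\ref{d.expand}) gives $g=g(0)(1-C)^{-1}.$
Conversely, for any such $C$ we have
$\partial_x(1-C)^{-1}=(1-C)^{-1}C_x,$ so the entries of $(1-C)^{-1}$ span a
stable subspace.

(ii): If $W$ and $W'$ are stable, so is $W+W',$ and so is $WW'+W$
by~(\ref{d.prod}).

(iii): The first assertion follows from~(ii).
If $u$ lies in a stable subspace $W$ and $u(0)=1,$ then~(\ref{d.prod})
gives $\partial_x(u^{-1})=-u^{-1}\partial_x u.$
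Hence $k\,u^{-1}+u^{-1}W$ is stable, which proves the second assertion.

(iv): Put $W_j=W\cap\m^j.$
Then $W_{j+1}$ consists of the $u\in W$ with $u(0)=0$ and all
$\partial_x u\in W_j.$
So the chain $W=W_0\supseteq W_1\supseteq\cdots$ is constant from its first
repetition on. Its intersection is zero, so $W_d=\{0\}.$
\end{proof}

\begin{lemma}\label{L.eval}
Let $(s_x)_{x\in X}$ be elements of a unital algebra $D,$ such that
$1-\sum C_x\,s_x$ is invertible over $D$ for all square matrices $C_x$ of a
common size over $k.$
Then there is a unique unital homomorphism $\varphi:R\to D$ with
$\varphi(x)=s_x$ for all $x\in X.$
\end{lemma}

\begin{proof}
Such a homomorphism must satisfy
\begin{equation}\label{d.rec}
\varphi(u)\ =\ u(0)+\sum_x\varphi(\partial_x u)\,s_x.
\end{equation}
On a stable subspace with basis $g,$ where $\partial_x g=gC_x,$ this
condition on a linear map reads $\varphi(g)(1-\sum C_x s_x)=g(0).$
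It has exactly one solution.
By uniqueness these solutions fit together to a linear map
$\varphi:R\to D,$ which takes $1$ to $1$ and $x$ to $s_x.$

Fix $u\in R,$ and let $\psi(v)=\varphi(uv)-\varphi(u)\varphi(v).$
From~(\ref{d.prod}) and~(\ref{d.rec}) we get
$\varphi(uv)=\varphi(u)v(0)+\sum\varphi(u\,\partial_x v)s_x,$ and hence
$\psi(v)=\sum\psi(\partial_x v)s_x.$
For $g$ as above this says $\psi(g)(1-\sum C_x s_x)=0.$
So $\psi=0.$
\end{proof}

\begin{lemma}\label{L.linear}
Let $M$ and $h$ be matrices over $R.$
If the equation $My=h$ has a solution $y$ over $\hat R,$ then it has one
over $R.$
\end{lemma}

\begin{proof}
We may suppose that $h$ is a column. Say $M$ is $n\times m.$
Take a finite-dimensional stable $W\subseteq R^n$ containing $h$ and the
columns of $M.$
Let $g$ be a matrix whose columns form a basis of $W\cap M\hat R^m,$ and
write $g=Mz$ with $z$ over $\hat R.$
By~(\ref{d.prod}),
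$M\partial_x z=\partial_x g-(\partial_x M)z(0),$ so the columns of
$M\partial_x z$ lie in $W\cap M\hat R^m.$
Thus $M\partial_x z=gC_x$ for matrices $C_x$ over $k.$
Expanding $z$ by~(\ref{d.expand}), we get $g=Mz(0)+g\sum C_x\,x,$ so
\[
g\ =\ M\,z(0)\,\Bigl(1-\sum C_x\,x\Bigr)^{-1}.
\]
Hence the columns of $g$ lie in $MR^m.$
So does $h,$ which is a $k$-linear combination of them.
\end{proof}

The two-sided analog of this lemma is false.
If $x,\,w,\,z$ are indeterminates, the equation $y-xyz=w$ has the unique
solution $y=\sum_{n\geq0}x^nwz^n.$
This is not rational, since the series $\partial_z^{\,n}y=x^ny$ are linearly
independent.
It is the position of the unknowns in~(\ref{d.arb}) that makes the next
result possible.

\section{The equation $f=arb.$}\label{S.arb}

\begin{theorem}\label{T.arb}
Let $f$ be a $p\times q$ matrix and $r$ an $n\times m$ matrix over $R.$
Then the following are equivalent, where $a$ denotes a $p\times n$ and $b$
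an $m\times q$ matrix.

\textup{(i)}~ For every $N,$ there exist $a,\,b$ over $\hat R$ with
$f\equiv arb\pmod{\m^N}.$

\textup{(ii)}~ There exist $a,\,b$ over $\hat R$ with $f=arb.$

\textup{(iii)}~ There exist $a,\,b$ over $R$ with $f=arb.$
\end{theorem}

\begin{proof}
Clearly (iii)$\implies$(ii)$\implies$(i). We may assume $f\neq0.$

(ii)$\implies$(iii):
Choose finite-dimensional stable subspaces $W\subseteq R^n$ and
$W'\subseteq R^p$ containing the columns of $r$ and of $f$ respectively.
By~(\ref{d.prod}), the space $W+r\hat R^m$ is stable.
Consider the $k$-subspace
\[
T\ =\ \{\,v\in W+r\hat R^m\mid a\,v\in W'\,\}
\]
of $\hat R^n.$ It contains the columns of $rb.$
When $v(0)=0,$ formula~(\ref{d.prod}) gives
$\partial_x(av)=a\,\partial_x v.$ Therefore
\begin{equation}\label{d.T}
\text{if } v\in T \text{ and } v(0)=0, \text{ then }
\partial_x v\in T \text{ for all } x\in X.
\end{equation}

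Let $t$ be an $n\times s$ matrix whose columns lie in $T,$ and whose
columns have as constant terms a basis of $\{v(0)\mid v\in T\}.$
By~(\ref{d.T}), each $v\in T$ can be written
$v=t\lambda+\sum_x v_x\,x,$ with $\lambda\in k^s$ and all $v_x\in T.$
Treating the $v_x$ in the same way, and continuing, we obtain in the limit
$v\in t\hat R^s.$
In particular,
\[
r\,b\ =\ t\,c
\]
for some matrix $c$ over $\hat R.$

By the definition of $T,$ the matrix $w'=at$ is rational, and $t=w+ru,$
where $w$ has columns in $W$ and $u$ is a matrix over $\hat R.$
Since $W$ contains the columns of $r,$ we can absorb $r\,u(0)$ into $w,$
and so assume $u(0)=0.$
Then $w(0)=t(0)$ has a left inverse $\mu$ over $k.$
The matrix $\mu w$ has constant term $1,$ so it is invertible over $R$ by
Lemma~\ref{L.rat}(iii).
Thus $w$ has a left inverse $w^-$ over $R.$

Now $wc=r(b-uc)$ and $w'c=arb=f.$
So the system
\begin{equation}\label{d.system}
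\begin{pmatrix} w & -r\\ w' & 0\end{pmatrix}
\begin{pmatrix} y\\ z\end{pmatrix}\ =\
\begin{pmatrix} 0\\ f\end{pmatrix},
\end{equation}
whose coefficients are rational, has a solution over $\hat R.$
By Lemma~\ref{L.linear} it has a solution $y,\,z$ over $R.$
For this solution $y=w^-rz,$ and so $f=(w'w^-)\,r\,z,$ as required.

(i)$\implies$(iii):
Let $K$ be the ultrapower of $k$ by a nonprincipal ultrafilter on the
positive integers.
Choose solutions modulo $\m^N$ for all $N.$
Taken coefficient by coefficient, they define matrices over
$K\langle\langle X\rangle\rangle.$
These solve~(\ref{d.arb}) exactly, because each coefficient of a product
depends on only finitely many coefficients of the factors.
The implication just proved, applied over $K,$ gives a solution $a,\,b$
that is rational over $K.$

Write the entries of $a$ and $b$ as in Lemma~\ref{L.rat}(i), and represent
the finitely many elements of $K$ that appear by sequences in $k.$
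We get sequences of matrices $a_N,\,b_N$ over $R$ which represent $a,\,b$
coefficientwise, and whose entries lie in stable subspaces of bounded
dimension.
By Lemma~\ref{L.rat}(ii) there is a $d,$ independent of $N,$ such that each
entry of $f-a_N\,r\,b_N$ lies in a stable subspace of dimension $\leq d.$
The finitely many coefficients of degree $<d$ of this matrix all vanish for
a set of $N$ in the ultrafilter.
For such $N,$ Lemma~\ref{L.rat}(iv) gives $f=a_N\,r\,b_N.$
\end{proof}

Take $f$ to be $1\times1$ and $r$ diagonal.
Then $arb$ is a sum $\sum a_ir_ib_i,$ and we have

\begin{corollary}\label{C.contract}
For every ideal $I$ of $R,$ one has $\hat R\,I\,\hat R\,\cap\,R=I.$\qed
\end{corollary}

One cannot replace $R$ by the polynomial algebra $k\langle X\rangle$ here,
since $x-x^2$ and $x$ generate the same ideal of $\hat R.$

\section{The main theorem on algebras.}\label{S.alg}

\begin{theorem}\label{T.alg}
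For an associative algebra $S$ over a field, the following conditions are
equivalent.

\textup{(i)}~ $S$ embeds in a homomorphic image of a direct product of
finite-dimensional nilpotent associative algebras.

\textup{(ii)}~ $S$ embeds in a homomorphic image of a pro-nilpotent
associative algebra.

\textup{(iii)}~ $S$ embeds in a Jacobson radical algebra.

\textup{(iv)}~ $S$ embeds in a unital algebra $D$ over which $1-u$ is
invertible for every square matrix $u$ with entries in $S.$
\end{theorem}

\begin{proof}
A direct product is the inverse limit of its finite subproducts, so
(i)$\implies$(ii).
The implications (ii)$\implies$(iii)$\implies$(iv) follow from the closure
properties recalled in \S\ref{S.defs}.

Assume~(iv), and let $(s_x)_{x\in X}$ generate $S,$ where $X$ may now be
infinite.
For finite $Y\subseteq X$ let $R_Y$ be the algebra of rational series in
$Y.$ Let $R_X$ be the union of these algebras, and $R_X^+$ its ideal of
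series without constant term.
The homomorphisms of Lemma~\ref{L.eval} are compatible, by uniqueness, and
give a homomorphism $\varphi:R_X\to D$ with $S\subseteq\varphi(R_X^+).$
Put $I=R_X^+\cap\ker\varphi.$
It suffices to embed $R_X^+/I$ as in~(i).

For finite $Y\subseteq X$ and $N\geq1,$ let $A_{Y,N}$ be the
finite-dimensional nilpotent algebra $\m/\m^N$ formed from $\ps{Y}.$
Let $A$ be the product of all the $A_{Y,N}.$
Define $\iota:R_X^+\to A$ by letting its $(Y,N)$-component set the
indeterminates outside $Y$ to zero and then truncate.
Let $J$ be the ideal of $A$ generated by $\iota(I).$
We shall be done if we show that $\iota^{-1}(J)=I.$

Suppose $\iota(f)=\sum_{i=1}^n a_i\,\iota(r_i)\,b_i,$ with $r_i\in I$ and
$a_i,b_i\in k+A.$
Choose a finite $Y$ such that $R_Y$ contains $f$ and all the $r_i.$
The $(Y,N)$-components of our equation show that $f$ and
$r=\mathrm{diag}(r_1,\dots,r_n)$ satisfy condition~(i) of
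Theorem~\ref{T.arb}.
By condition~(iii) of that theorem, $f$ lies in the ideal of $R_Y$
generated by the $r_i.$ So $f\in I.$
\end{proof}

For instance, the theorem applies to every nil algebra, including the simple
nil algebras of Smoktunowicz \cite{Sm}.
The same results give a Nullstellensatz for radical algebras.

\begin{corollary}\label{C.null}
Let $f,r_1,\dots,r_n$ be noncommutative polynomials without constant term
in a finite set $X$ of indeterminates.
Then $f$ lies in the ideal of $\ps{X}$ generated by $r_1,\dots,r_n$ if and
only if $f$ vanishes at every common zero of $r_1,\dots,r_n$ in every
Jacobson radical $k$-algebra.
\end{corollary}

\begin{proof}
For ``if'', evaluate at the images of the indeterminates in the radical
algebra $\m/(r_1,\dots,r_n).$
For ``only if'', Corollary~\ref{C.contract} puts $f$ in the ideal of $R$
generated by the $r_i,$ and by Lemma~\ref{L.eval}, evaluation at a point of a
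radical algebra extends to $R.$
\end{proof}

So the method of \cite{SC}, which is to impose relations on a power series
algebra, succeeds whenever any radical algebra has the desired elements.

\section{Lie algebras.}\label{S.Lie}

We shall apply Theorem~\ref{T.alg} to universal enveloping algebras $U(L).$
The lemma needed is a Lie analog of a theorem of Howie and Schneebeli
\cite{HS} on locally indicable groups.

\begin{lemma}\label{L.inj}
Let $L$ be a Lie algebra with no nonzero finitely generated perfect
subalgebra, and $\theta:P\to Q$ a homomorphism of free right
$U(L)$-modules.
If $\theta\otimes_{U(L)}k$ is injective, then so is $\theta.$
\end{lemma}

\begin{proof}
Suppose $0\neq v\in\ker\theta.$
Write $v$ as a linear combination of terms $b\,e_1\cdots e_j,$ where $b$
belongs to a given basis of $P$ and $e_1,\dots,e_j\in L.$
Call $j$ the degree of the term, and let $n_j$ be the number of terms of
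degree $j.$
Sequences $(n_j)$ of finite support are well-ordered by comparison at the
largest index where they differ.
Among all counterexamples, and all choices of basis, of $v,$ and of
expression for $v,$ take one whose sequence is least.

Let $H$ be the subalgebra generated by the factors $e_i$ that occur.
By the Poincar\'e--Birkhoff--Witt theorem $Q$ is free over $U(H).$
The restriction of $\theta$ to $\bigoplus_b b\,U(H)$ satisfies our
hypothesis over $U(H),$ since
$\bigoplus_b b\,k\to Q\otimes_{U(L)}k$ factors through $Q\otimes_{U(H)}k.$
So we may assume $L=H.$
Clearly $L\neq\{0\},$ so there is a nonzero homomorphism $\chi:L\to k.$
Let $L'$ be its kernel.
Let $d$ be the largest degree of a term with a factor outside $L',$ choose
such a factor $t$ in a term of degree $d,$ and scale $\chi$ so that
$\chi(t)=1.$

The modules $P$ and $Q$ are free over $U(L'),$ and the elements $b\,t^i$
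$(i\geq0)$ form a basis of $P.$
The map $\theta\otimes_{U(L')}k$ is a homomorphism of free $k[t]$-modules
which is injective modulo $t,$ and is therefore injective.
So $\theta$ is also a counterexample over $U(L').$

In our expression for $v,$ write each factor $e$ as $e'+\chi(e)t$ with
$e'\in L'.$
Expand, and move the $t$'s to the left by the rule $e't=te'+[e',t].$
The terms of degree $>d$ are unchanged.
Any other term $b\,e_1\cdots e_j$ becomes $b\,e_1'\cdots e_j',$ plus terms
in which a basis element $b\,t^i$ is followed by fewer than $j$ elements of
$L'.$
Since $t'=0,$ at least one term of degree $d$ disappears.
This contradicts minimality.
\end{proof}

\begin{theorem}\label{T.Lie}
If a Lie algebra $L$ embeds in a homomorphic image of a pro-nilpotent Lie
algebra, then it has no nonzero finitely generated perfect subalgebra.
The converse holds if $U(L)$ is an Ore domain.

In particular, every solvable Lie algebra has such an embedding, and a
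finite-dimensional Lie algebra has one if and only if it is solvable.
\end{theorem}

\begin{proof}
The first assertion is proved like its analog for groups
\cite[\S3]{NST}.
Let $h$ be a homomorphism on a pro-nilpotent Lie algebra $A,$ and suppose
that $h(a_1),\dots,h(a_n)$ generate a perfect subalgebra.
Map the completed free Lie algebra $\Lambda$ on $x_1,\dots,x_n$ to $A$ by
$x_i\mapsto a_i,$ and let $J$ be the kernel of the composite with $h.$
Then $J$ contains elements $r_i=x_i-w_i,$ where $w_i$ has no terms of
degree $1.$
A homogeneous element of degree $d\geq2$ has the form $\sum[x_j,y_j]$ with
the $y_j$ of degree $d-1,$ and differs from $\sum[r_j,y_j]$ by terms of
higher degree.
Successive approximation now gives $w_i\in\sum_j[r_j,\Lambda]\subseteq J.$
So $x_i\in J,$ and the subalgebra is zero.

For the converse, let $D$ be the division ring of fractions of $U(L),$ and
$S$ the augmentation ideal of $U(L).$
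If $u$ is an $n\times n$ matrix over $S,$ then $1-u$ is injective on
$U(L)^n$ by Lemma~\ref{L.inj}.
Clearing denominators, we see that it is injective on $D^n,$ and hence
invertible.
By Theorem~\ref{T.alg}, $S$ embeds in an image of a pro-nilpotent
associative algebra.
Under commutator brackets the latter is a pro-nilpotent Lie algebra, and
$L\subseteq S.$

Finally, if $L$ is solvable, then $U(L)$ is built from $k$ by a possibly
transfinite sequence of differential polynomial extensions, and so is an Ore
domain.
A finite-dimensional Lie algebra that is not solvable has a nonzero perfect
subalgebra.
\end{proof}

\section{Null families in free groups.}\label{S.tower}

We turn to groups.

\begin{definition}\label{D.null}
A finite family $(w_i)$ of elements of a free group $F$ is {\em null} in
$F$ \textup{(}with respect to $\cC)$ if there are conjugates $u_i$ of the
$w_i$ in $\hat F$ whose product, in some order, is $1.$
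It is {\em tight} in $F$ if, moreover, these $u_i$ can be chosen to generate
$\hat F$ topologically.
\end{definition}

Conjugacy classes commute as subsets, so the order is irrelevant to
nullity.
Homomorphisms between free groups extend to the completions, and so take
null families to null families.
The following lemma is essentially in \cite{GR} and \cite{G17}.

\begin{lemma}\label{L.crit}
Let $G=F/N$ with $F$ free, and let $K$ be the normal subgroup of $\hat F$
generated by $N.$ Then the following are equivalent.

\textup{(i)}~ $G$ embeds in a homomorphic image of a pro-$\cC$ group.

\textup{(ii)}~ $F\cap K=N.$

\textup{(iii)}~ Whenever $(f^{-1},r_1,\dots,r_n)$ is null in $F$ and
$r_1,\dots,r_n\in N,$ one has $f\in N.$

\textup{(iv)}~ $G$ is $\cC$-approximable.
\end{lemma}

\begin{proof}
Condition~(iii) restates~(ii), and~(ii) says that $G$ embeds in $\hat F/K.$
Conversely, if $G\subseteq P/M$ with $P$ a pro-$\cC$ group, lift $F\to G$ to
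a map $F\to P,$ and extend this to $\hat F.$
The kernel of $\hat F\to P/M$ contains $K$ and meets $F$ in $N,$
giving~(ii).

For $F$ of finite rank, (iv) holds if and only if every product of finitely
many conjugacy classes of elements of $N$ has its closure, in the pro-$\cC$
topology of $F,$ inside $N$ \cite[\S3, Theorem~2]{NST}.
By compactness, this is~(iii).
In general, (iv) can be tested on finitely generated subgroups
\cite[\S2]{NST}. So can~(iii), by retracting $F$ onto the subgroup generated
by finitely many basis elements.
\end{proof}

For the rest of this section $\cC$ is $\Gp,$ $\Sol$ or $\Fin.$
These classes are closed under extensions, which has the following standard
consequence \cite[\S\S3.1--3.2]{RZ}.
\begin{equation}\label{d.open}
\begin{minipage}[c]{.85\textwidth}
If $F$ is free of finite rank, $O$ is an open subgroup of $\hat F,$ and
$E=O\cap F,$ then $\hat F=OF,$ and the natural map $\hat E\to O$ is an
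isomorphism.
\end{minipage}
\end{equation}

\begin{proposition}\label{P.tower}
Every null family in a free group $F$ can be partitioned into subfamilies,
each of which becomes, when its members are replaced by suitable conjugates
in $F,$ a tight family in some finitely generated subgroup of $F.$
\end{proposition}

\begin{proof}
Write the members $w_i$ of the family as words in a basis $X$ of $F.$
We use induction on the sum $\ell$ of their lengths, for all free groups and
bases at once.
If $\ell=0,$ the family is tight in the trivial subgroup.
So let $\ell>0.$
Killing the basis elements that are not used, we may assume that every
member of $X$ occurs in some $w_i.$

Choose conjugates $u_i=a_iw_ia_i^{-1}$ $(a_i\in\hat F)$ with product $1.$
If they generate $\hat F$ topologically, we are done.
If not, they lie in a proper open subgroup $O.$
Let $E=O\cap F,$ and use~(\ref{d.open}) to write $a_i=c_it_i$ with
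$c_i\in O$ and $t_i\in F.$ Then
\[
v_i\ =\ t_iw_it_i^{-1}\ =\ c_i^{-1}u_i\,c_i
\]
lies in $E.$ Since $O=\hat E,$ the family $(v_i)$ is null in $E.$

Let $\Gamma$ be the graph whose vertices are the cosets $Et$ $(t\in F),$
with an edge labeled $x$ from $Et$ to $Etx$ for each $x\in X.$
It is finite and connected, and has more than one vertex.
As $v_i\in E,$ the word $w_i,$ read from the vertex $Et_i,$ traces a closed
path $\gamma_i.$
These paths have total length $\ell.$
Given any maximal tree in $\Gamma,$ the group $E$ has a basis indexed by the
edges outside the tree.
In that basis $v_i$ is conjugate within $E$ to the word $v_i'$ obtained by
following $\gamma_i$ and omitting the edges of the tree.
The family $(v_i')$ is again null in $E.$

Suppose first that some $\gamma_i$ uses an edge with distinct endpoints.
Choose the tree to contain that edge.
Then the $v_i'$ have total length less than $\ell,$ and the inductive
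hypothesis in $E$ gives the result.

Otherwise each $\gamma_i$ stays at a single vertex.
The nonempty $\gamma_i$ cannot all stay at the same vertex, since every
member of $X$ would then fix that vertex, and $\Gamma$ would have no other.
Pick a vertex carrying a nonempty $\gamma_i,$ and split the family $(v_i')$
in two, according to whether the path is at that vertex or not.
The two parts involve disjoint sets of basis elements of $E.$
Killing one of these sets, we see that the other part is null in $E.$
Each part has total length less than $\ell,$ so the inductive hypothesis
applies to both.
\end{proof}

\begin{lemma}\label{L.tight}
Let $(w_i)$ be tight in a finitely generated free group $E,$ and let $M$ be a
normal subgroup of $E$ containing all the $w_i$ with at most one exception.
Then

\textup{(i)}~ The product of the $w_i$ lies in $[E,E].$

\textup{(ii)}~ The normal subgroup of $\hat E$ generated by $M$ contains a
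finite set that generates $\hat E$ topologically.

\textup{(iii)}~ $E/M$ has no nontrivial quotient in $\cC.$
\end{lemma}

\begin{proof}
The product of the $w_i$ has trivial image in every abelian quotient of $E$
that lies in $\cC.$
These quotients separate the points of the free abelian group $E/[E,E],$
which proves~(i).
Take $u_i$ as in Definition~\ref{D.null}.
Since their product is $1,$ they still generate $\hat E$ topologically when
the exceptional one is left out. This proves~(ii).
A homomorphism from $E$ to a member of $\cC$ extends continuously to
$\hat E,$ so~(ii) implies~(iii).
\end{proof}

\section{The main theorem on groups.}\label{S.gp}

We shall quote two facts about a profinite group $P$ generated topologically
by $y_1,\dots,y_m.$ Write $[P,y]=\{[a,y]\mid a\in P\}.$
\begin{equation}\label{d.Stroud}
\begin{minipage}[c]{.85\textwidth}
If $P$ is a pro-$p$ group, then $[P,P]=[P,y_1]\cdots[P,y_m].$
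\end{minipage}
\end{equation}
\begin{equation}\label{d.NS}
\begin{minipage}[c]{.85\textwidth}
In any case, every normal subgroup of $P$ that contains $y_1,\dots,y_m$
contains $[P,P].$
\end{minipage}
\end{equation}
The first is the profinite form of an elementary lemma of Stroud
\cite[\S1, (B)]{NS}.
The second follows from a theorem of Nikolov and Segal
\cite[Theorem~1.6]{NS}, which expresses $[P,P]$ as a finite product of sets
$[P,y_i^{\pm1}].$
It depends on the classification of finite simple groups, and we use it only
in part~(iv) below.

\begin{theorem}\label{T.gp}
Let $G$ be any group, and write $G=F/N$ with $F$ free.

\textup{(i)}~ $G$ embeds in a homomorphic image of a pro-$p$ group if and
only if every nonabelian finitely generated subgroup of $G$ maps onto $\Z/p.$

\textup{(ii)}~ $G$ embeds in a homomorphic image of a pro-$\Sol$ group if and
only if it has no nontrivial finitely generated perfect subgroup.

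\textup{(iii)}~ $G$ embeds in a homomorphic image of a pro-$\Nil$ group if
and only if
\begin{equation}\label{d.nil}
\bigcap_{j=1}^m\,[E_j,E_j]\,[F,N]\ \subseteq\ N
\end{equation}
for all finitely generated subgroups $E_1,\dots,E_m$ of $F$ $(m\geq1)$ whose
images in $G$ have finite abelianizations, of orders with greatest common
divisor $1.$

\textup{(iv)}~ $G$ embeds in a homomorphic image of a profinite group if and
only if every nontrivial finitely generated subgroup of $G$ has a nontrivial
quotient approximable by finite simple groups $\mathrm{PSL}_n(q).$
It is enough that each have a nontrivial weakly sofic quotient.

By Lemma~\ref{L.crit}, these four conditions also characterize
approximability by $\Gp,$ $\Sol,$ $\Nil$ and $\Fin$ respectively.
\end{theorem}

\begin{proof}
{\em Sufficiency in} (i), (ii) {\em and} (iv).
Let $\cC$ be the class concerned, and let $(f^{-1},r_1,\dots,r_n)$ be null in
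$F,$ with all $r_i\in N.$
By Lemma~\ref{L.crit} we must show $f\in N.$
Apply Proposition~\ref{P.tower}, and look at the subfamily containing
$f^{-1}.$
After conjugating it as a whole, we get a finitely generated subgroup $E$ of
$F,$ and a tight family in $E$ consisting of $f^{-1}$ and some members of
$M=E\cap N.$
Let $H=E/M,$ a finitely generated subgroup of $G.$
By Lemma~\ref{L.tight},
\begin{equation}\label{d.key}
\begin{minipage}[c]{.85\textwidth}
$H$ has no nontrivial quotient in $\cC,$ and the image of $f$ in $G$ lies in
$[H,H].$
\end{minipage}
\end{equation}

In case~(i), $H$ does not map onto $\Z/p,$ so it is abelian, and $f\in N.$

In case~(ii), the finitely generated abelian group $H/[H,H]$ has no
nontrivial finite quotient.
So $H$ is perfect, hence trivial, and $f\in N.$

In case~(iv), $H$ is perfect for the same reason.
Let $E/M'$ be a weakly sofic quotient of $H,$ and $K'$ the normal subgroup of
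$\hat E$ generated by $M'.$
By Lemma~\ref{L.tight}(ii) and~(\ref{d.NS}), $K'$ contains
$[\hat E,\hat E].$
By Lemma~\ref{L.crit}, $M'=E\cap K'.$
So $E/M'$ is abelian as well as perfect, and is trivial.
Our hypothesis now makes $H$ trivial, and again $f\in N.$

{\em Sufficiency in} (iii).
Let $(f^{-1},r_1,\dots,r_n)$ be null with respect to $\Nil,$ with all
$r_i\in N,$ and put $g=f^{-1}r_1\cdots r_n.$
For each prime $p$ the family is null with respect to $\Gp.$
Apply Proposition~\ref{P.tower}, arranging as before that $f^{-1}$ is left
unconjugated.
Let $E_p$ be generated by the finitely many subgroups of $F$ in which the
various subfamilies are tight, and let $H_p$ be its image in $G.$

By Lemma~\ref{L.tight}(iii), $H_p$ is generated by subgroups that do not map
onto $\Z/p.$
So $H_p$ does not map onto $\Z/p,$ and its abelianization is finite of order
prime to $p.$
By Lemma~\ref{L.tight}(i), $[E_p,E_p]$ contains a product, in some order, of
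$f^{-1}$ and one conjugate of each $r_i.$
The $r_i$ are central modulo $[F,N],$ so $g\in[E_p,E_p][F,N].$
Now apply~(\ref{d.nil}) to the $E_p,$ where $p$ runs over $2$ and the primes
dividing the order of $H_2/[H_2,H_2].$
We get $g\in N,$ and hence $f\in N.$

{\em Necessity.}
In (ii) and (iv) this is given by (\ref{d.NST1}) and (\ref{d.NST2}).

For the other two parts, let $E$ be a finitely generated subgroup of $F.$
Choose $y_1,\dots,y_l\in E\cap N$ generating the image of $E\cap N$ in
$E/[E,E].$
Let $p$ be any prime such that the image of $E$ in $G$ does not map onto
$\Z/p.$
Then the $y_i$ generate $E$ modulo $[E,E]E^p,$ so they generate its pro-$p$
completion topologically.
Writing $\hat F_p$ for the pro-$p$ completion of $F,$ we deduce
from~(\ref{d.Stroud}) that
\begin{equation}\label{d.EE}
[E,E]\ \subseteq\ [\hat F_p,y_1]\cdots[\hat F_p,y_l]
\quad\text{in }\hat F_p.
\end{equation}
If $G$ embeds as in~(i), Lemma~\ref{L.crit}(ii) now gives
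$[E,E]\subseteq N,$ as required.

In case~(iii) we have $\hat F=\prod_p\hat F_p.$
For a set $\pi$ of primes and $a\in\hat F,$ let $a_\pi$ be the element that
agrees with $a$ at the primes in $\pi$ and is trivial elsewhere.
Let $K$ be as in Lemma~\ref{L.crit}, and let $g$ lie in the left side
of~(\ref{d.nil}).
Partition the primes into sets $\pi_1,\dots,\pi_m,$ so that no member of
$\pi_j$ divides the order of the abelianized image of $E_j.$

Fix $j,$ put $\pi=\pi_j,$ and write $g=cd$ with $c\in[E_j,E_j]$ and
$d\in[F,N].$
For $a\in\hat F$ and $y\in N$ we have $[a,y]_\pi=[a_\pi,y]\in K.$
This shows that $d_\pi\in K.$
The elements $y_i$ in~(\ref{d.EE}), for $E=E_j,$ do not depend on
$p\in\pi.$
So $c_\pi=[a_1,y_1]\cdots[a_l,y_l]$ for suitable
$a_i\in\prod_{p\in\pi}\hat F_p,$ and $c_\pi\in K$ too.
Thus $g=g_{\pi_1}\cdots g_{\pi_m}$ lies in $F\cap K=N.$
\end{proof}

\begin{corollary}\label{C.LI}
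\textup{(i)}~ Every locally indicable group is approximable by finite
$p$-groups, for every prime $p.$

\textup{(ii)}~ Every locally graded group is weakly sofic.\qed
\end{corollary}

Both statements follow directly from~(\ref{d.key}), so neither depends
on~(\ref{d.NS}).

\section{Examples.}\label{S.eg}

Corollary~\ref{C.null} lets one replace calculations with power series by the
construction of any convenient radical algebra.
We illustrate this with \cite[Example~11]{B}.

\begin{example}\label{E.xyz}
In $\ps{x,y,z}$ one has $y\notin(y-xyz).$
\end{example}

\begin{proof}[Construction and proof]
Consider the upper triangular $2\times2$ matrices over $k(t)$ whose first
diagonal entry vanishes at $t=0$ and whose second vanishes at $t=\infty.$
They form a radical algebra.
In it, the elements $x=t\,e_{11},$ $y=e_{12}$ and $z=t^{-1}e_{22}$ satisfy
$xyz=y\neq0.$
\end{proof}

Finite groups already distinguish the four cases of Theorem~\ref{T.gp}.

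\begin{example}\label{E.finite}
A finite group is $\Gp$-approximable if and only if it has an abelian normal
$p$-complement.
The group $S_3\times A_4$ is $\Nil$-approximable, but not $\Gp$-approximable
for any $p.$
The group $S_4$ is $\Sol$-approximable but not $\Nil$-approximable, and $A_5$
is not $\Sol$-approximable.
\end{example}

\begin{proof}
Let $H$ be the least normal subgroup of $p$-power index in a finite group
$G.$
It does not map onto $\Z/p,$ and contains every subgroup with that property.
So the condition of Theorem~\ref{T.gp}(i) says that $H$ is abelian, in which
case its order is prime to $p.$
This condition holds for $S_3$ only when $p=2,$ and for $A_4$ only when
$p=3.$
Their product therefore embeds in an image of the product of a pro-$2$ and a
pro-$3$ group.
For $S_4,$ take $F$ of finite rank, $E_1=F,$ and $E_2$ the inverse image of
$A_4.$
The abelianizations have orders $2$ and $3,$ and the left side
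of~(\ref{d.nil}) contains $[E_2,E_2]\not\subseteq N.$
The statements about $\Sol$ follow from Theorem~\ref{T.gp}(ii).
\end{proof}

\begin{example}\label{E.LI}
For every prime $p,$ all torsion-free one-relator groups and all bi-orderable
groups are approximable by finite $p$-groups.
This includes Thompson's group $F$ and its commutator subgroup, which is an
infinite simple group.
\end{example}

\begin{proof}
Torsion-free one-relator groups are locally indicable \cite{Br}.
So are bi-orderable groups, since a nontrivial finitely generated one has a
nontrivial archimedean ordered quotient.
For the bi-orderability of Thompson's group and the simplicity of its
commutator subgroup, see \cite[\S4]{CFP}.
Now apply Corollary~\ref{C.LI}(i).
\end{proof}

The last group is an explicit example of the kind asked about at the end of
\cite[\S3]{NST}.

\section{Questions.}\label{S.questions}

Theorem~\ref{T.Lie} settles \cite[Question~24]{B} over a field, in the
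negative, but it falls short of a full characterization.

\begin{question}\label{Q.Lie}
Does every Lie algebra without nonzero finitely generated perfect subalgebras
embed in a homomorphic image of a pro-nilpotent Lie algebra?
Does it embed in a Jacobson radical associative algebra?
\end{question}

The proof of Theorem~\ref{T.arb} uses the fact that $k$ is a field to split
the injective map $w(0).$

\begin{question}\label{Q.ring}
Does every Jacobson radical ring embed in a homomorphic image of an inverse
limit of nilpotent associative rings?
\end{question}

Finally, our inverse limits of groups have been limits of finite groups.
The conditions we found remain sufficient if infinite groups are allowed.

\begin{question}\label{Q.infinite}
Are the conditions of Theorem~\ref{T.gp}\textup{(ii)} and \textup{(iii)}
still necessary for inverse limits of arbitrary solvable, respectively
nilpotent, groups?
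\end{question}

\end{document}
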